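\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Parameter Space of Canonical Genus Four Curves and Hilbert's Fourteenth Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The intersections of a quadric and a cubic in $\mathbb{P}^{3}$ are parametrized by a $\mathbb{P}^{15}$-bundle over $\mathbb{P}^{9}$. Casalaina-Martin, Jensen and Laza, and then Benoist, asked whether this variety is a Mori dream space. We show that over the complex numbers it is not, and that the same holds in $\mathbb{P}^{N}$ for every $N\geq3$. Equivalently, the polynomials in a quadratic form $Q$ and a cubic form $F$ that are invariant under $F\mapsto F+\ell Q$ form a ring that is not finitely generated. For $N=3$ we also answer their second question by proving that the discriminant spans an extremal ray of the effective cone. Moreover, no projective compactification of the Hilbert scheme of smooth canonical curves of genus four is a Mori dream space. The main step of the proof is a vanishing theorem for the symmetric powers of the Hodge bundle.
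\end{abstract}

\tableofcontents

\section{Introduction}

The birational geometry of parameter spaces, the invariant theory of unipotent groups and the theory of modular forms meet in the problem of finite generation of section rings. Hu and Keel \cite{HK} showed that the Cox ring of a projective variety is finitely generated precisely when the minimal model program can be carried out on it in every direction. Such varieties are called Mori dream spaces. A Cox ring is often the ring of invariants of a vector group, and then the problem is an instance of the fourteenth problem of Hilbert.

In this paper we treat the most classical complete intersections of unequal degrees. Let $d_{1}<d_{2}$. A complete intersection of degrees $(d_{1},d_{2})$ in $\mathbb{P}^{N}$ is given by its equation of degree $d_{1}$ and by an equation of degree $d_{2}$ taken modulo the first one. These data are parametrized by a projective bundle $\overline{H}{}_{d_{1},d_{2}}^{(N)}$ over a projective space. It contains the discriminant divisor $\Delta$. Benoist \cite[Questions 0.3 and 0.4]{B1} posed the following two questions.
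\begin{quote}
Is $\overline{H}{}_{d_{1},d_{2}}^{(N)}$ a Mori dream space? Does $\Delta$ span an extremal ray of its effective cone?
\end{quote}
As he records, for $\overline{H}=\overline{H}{}_{2,3}^{(3)}$ they were first asked by Casalaina-Martin, Jensen and Laza, who constructed log canonical models of $\overline{M}_{4}$ as quotients of $\overline{H}$ in \cite{CJL1} and \cite{CJL2}. Benoist answered both questions positively in the degenerate cases $d_{1}=1$ and $N=1$. To our knowledge the first question has remained open in every case with $d_{1}\geq2$ and $N\geq3$.

We answer both questions for $\overline{H}$. The answer to the first is negative (Theorem \ref{main}), and it stays negative for $\overline{H}{}_{2,3}^{(N)}$ for all $N\geq3$ (Theorem \ref{allN}). The answer to the second is positive (Theorem \ref{cones}). We also prove that the Hilbert scheme $H=\overline{H}-\Delta$ of smooth canonical curves of genus four has no projective compactification that is a Mori dream space, and none whose boundary has codimension at least two (Theorem \ref{compact}).

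The first result has an elementary formulation. The Cox ring $R$ of $\overline{H}$ consists of the polynomials in the $30$ coefficients of a quadratic form $Q$ and a cubic form $F$ in four variables that are unchanged by the substitutions
\[
(Q,F)\longmapsto(Q,F+\ell Q),\qquad\ell\text{ a linear form.}
\]
It is graded by the degrees in $Q$ and in $F$. For example, the resultant of the restrictions of $Q$ and $F$ to a fixed line has bidegree $(3,2)$, and the discriminant $\delta$ has bidegree $(33,34)$. We show that $R$ is not finitely generated. The reason cannot be seen in the cones of divisors on $\overline{H}$, since the nef, movable and effective cones are all rational polyhedral. It is found in the action of $SL_{4}$. Call a covariant of degree $n$ and order $k$ an equivariant map from pairs $(Q,F)$ to forms of degree $k$ whose coefficients belong to $R$ and have bidegree $(n,n)$. Thus $\delta\cdot Q$ has degree $34$ and order $2$. We prove that for all non-zero covariants of positive degree
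\begin{equation}
\frac{k}{n}<1,\qquad\text{while}\qquad\sup\frac{k}{n}=1. \label{intro}
\end{equation}
In a finitely generated ring the supremum would be attained on a generator.

Both parts of (\ref{intro}) come from Hodge theory. The Poincar\'{e} residue identifies linear forms with holomorphic differentials on the curve $Q=F=0$. It turns a covariant of degree $k+4j$ and order $k$ into a section of
\[
\mathrm{Sym}^{k}\mathbb{E}\otimes(\det\mathbb{E})^{j},
\]
where $\mathbb{E}$ is the Hodge bundle on the moduli space of curves of genus four. Since $\mathbb{E}$ is nef, such sections exist with $j/k$ arbitrarily small. For $j=0$ we show that there are none. A section would be constant along the families of Jacobians with a fixed elliptic factor. These families are dense, and their tangent directions depend antiholomorphically on the point of the fibre of $\mathbb{E}^{\ast}$. This forces the section to be parallel for the Hodge metric, which the curvature does not allow.

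Several ingredients have been used before. The description of $R$ as a ring of invariants is due to Benoist \cite{B1}. The counterexamples to Hilbert's problem of Nagata \cite{N} and Mukai \cite{Mu} also involve vector groups, but they depend on configurations of points in general position. The passage between covariants and vector-valued modular forms was developed in genus two and three by Cl\'{e}ry, Faber and van der Geer \cite{CFG1}, \cite{CFG2}. On the whole moduli space of abelian varieties, the vanishing of the sections of $\mathrm{Sym}^{k}\mathbb{E}$ goes back to Freitag \cite{Fr} and Weissauer \cite{W}. Grundh observed that the vector-valued Siegel modular forms of degree two do not form a finitely generated ring, see \cite{G}. These results do not apply here, because the Jacobians of genus four fill only a hypersurface. The density of Jacobians with an elliptic factor was proved by Colombo and Pirola \cite{CP}, and we use the same kind of perturbation argument. The families that occur are leaves of the isoperiodic foliation studied in \cite{McM} and \cite{CDF}, but we do not need its dynamics.

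The sections are arranged in the following way.

In \textbf{Section 2} we describe the Cox ring and the discriminant.

In \textbf{Section 3} we identify covariants with sections of bundles on the moduli space and prove a version of the Koecher principle. From it we obtain the effective and the movable cones.

In \textbf{Section 4} we prove the existence theorem and the vanishing theorem for the symmetric powers of the Hodge bundle.

In \textbf{Section 5} we deduce that $R$ is not finitely generated.

In \textbf{Section 6} we pass to $\mathbb{P}^{N}$ and to other compactifications of $H$.

Some problems are left open. We say nothing about degrees other than $(2,3)$, or about positive characteristic. Benoist's motivation was to construct complete curves in $H$ by contracting $\Delta$. Theorem \ref{compact} shows that no such contraction exists over $\mathbb{C}$, but it does not decide whether $H$ contains a complete curve.

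\section{Complete Intersections and Their Cox Ring}

This section fixes the notation. All varieties are defined over $\mathbb{C}$.

\subsection{Basic Definitions}

Let $S_{d}=H^{0}(\mathbb{P}^{3},\mathcal{O}(d))$. We write $GL_{4}=GL(S_{1})$ and $SL_{4}=SL(S_{1})$. The vector group $\Gamma=S_{1}$ acts on $A=S_{2}\oplus S_{3}$ by $\ell\cdot(Q,F)=(Q,F+\ell Q)$. Set
\[
R=\mathbb{C}[A]^{\Gamma}=\bigoplus_{m,n\geq0}R_{m,n},
\]
where $m$ is the degree in $Q$ and $n$ is the degree in $F$.

\begin{definition}
$\overline{H}$ is the projective bundle over the space of quadrics $\mathbb{P}^{9}$ whose fibre over $[Q]$ is the space of lines in $S_{3}/QS_{1}$. The open subset $H\subset\overline{H}$ consists of the points for which $Q=F=0$ is a smooth curve.
\end{definition}

The pairs with $Q\neq0$ and $F\notin QS_{1}$ form a torsor over $\overline{H}$ under $\Gamma\rtimes\mathbb{G}_{m}^{2}$. The remaining pairs have codimension at least two in $A$. Therefore the Picard group of $\overline{H}$ consists of line bundles $\mathcal{O}(m,n)$ with
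\[
H^{0}(\overline{H},\mathcal{O}(m,n))=R_{m,n},
\]
and $R$ is the Cox ring of $\overline{H}$, see \cite{B1}. The bundle $\mathcal{O}(1,0)$ comes from $\mathbb{P}^{9}$. By \cite[Proposition 2.9]{HK}, $\overline{H}$ is a Mori dream space if and only if $R$ is finitely generated. We put
\[
L=\mathcal{O}(1,1).
\]

\subsection{The Discriminant}

Let $A^{\mathrm{sm}}\subset A^{\mathrm{nod}}\subset A$ be the following open sets. On $A^{\mathrm{sm}}$ the scheme $C_{Q,F}=\{Q=F=0\}$ is a smooth curve. On $A^{\mathrm{nod}}$ it is an integral curve that is smooth or has a single node.

\begin{lemma}
\label{codim}$A-A^{\mathrm{sm}}$ is an irreducible hypersurface, and $A-A^{\mathrm{nod}}$ has codimension at least two.
\end{lemma}

\textbf{Proof:} Consider the triples $(Q,F,x)$ such that $Q(x)=F(x)=0$ and the differentials of $Q$ and $F$ at $x$ are linearly dependent. For fixed $x\in\mathbb{P}^{3}$ these are two linear conditions together with the condition that a $2\times3$ matrix has rank at most one. They define an irreducible subvariety of codimension $4$ in $A$. Hence the triples form an irreducible variety of dimension $29$, whose image in $A$ is the closed set $A-A^{\mathrm{sm}}$.

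A smooth quadric contains an integral curve of type $(3,3)$ with a single node. Over the corresponding pair $(Q,F)$ there is exactly one triple. So $A-A^{\mathrm{sm}}$ is irreducible of dimension $29$ and meets $A^{\mathrm{nod}}$. Lemma \ref{codim} is proved. $\blacksquare$

The equation $\delta$ of this hypersurface has bidegree $(33,34)$, see \cite{B2} or \cite{CJL2}. It defines the prime divisor $\Delta=\overline{H}-H$, and
\begin{equation}
\mathcal{O}(\Delta)=\mathcal{O}(33,34). \label{class}
\end{equation}

\section{Modular Interpretation of Covariants}

We now transfer the problem to the moduli space of curves. The first consequence will be a description of the cones of divisors on $\overline{H}$.

\subsection{The Hodge Bundle and the Residue}

Let $\overline{\mathcal{M}}_{4}$ be the moduli stack of stable curves of genus four. It is smooth of dimension $9$ and has a projective coarse space. Denote its boundary divisors by $D_{0},D_{1},D_{2}$, where the general point of $D_{0}$ is an irreducible curve with one node. Let $\mathcal{M}^{\circ}$ be the open substack of smooth non-hyperelliptic curves. Its complement in $\mathcal{M}_{4}$ has dimension $7$, and the canonical embedding gives $\mathcal{M}^{\circ}=[H/PGL_{4}]$.

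The Hodge bundle $\mathbb{E}$ has the fibre $H^{0}(C,\omega_{C})$ over a curve $C$. Let $\lambda=\det\mathbb{E}$. We use two standard facts.

\textbf{a.} A positive power of $\lambda$ is globally generated on $\overline{\mathcal{M}}_{4}$, and $\lambda^{9}>0$. Indeed, such a power is the pullback of a very ample bundle under the Torelli map to the Satake compactification, and this map is generically finite onto its image. See \cite{HM} and \cite[Chapter V]{FC}.

\textbf{b.} The bundle $\mathbb{E}$ is nef on $\overline{\mathcal{M}}_{4}$. For a family over a complete curve with smooth general fibre this is the theorem of Fujita \cite{Fu}. In general, after a finite base change, the residues at the nodes present $\mathbb{E}$ as an extension of a trivial bundle by the Hodge bundles of the normalized components.

The curves $C_{Q,F}$ define a morphism
\[
\mu:A^{\mathrm{nod}}\longrightarrow\overline{\mathcal{M}}_{4}-(D_{1}\cup D_{2}).
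\]
Fix a non-zero section $\Omega$ of $\Omega_{\mathbb{P}^{3}}^{3}(4)$. It is invariant under $SL_{4}$. By adjunction the Poincar\'{e} residue gives isomorphisms
\[
\rho_{Q,F}:S_{1}\longrightarrow H^{0}(C_{Q,F},\omega),\qquad\ell\longmapsto\mathrm{Res}\,\frac{\ell\,\Omega}{QF}.
\]
Together they form an $SL_{4}$-equivariant trivialization $\rho$ of $\mu^{\ast}\mathbb{E}$. For $t,u\in\mathbb{C}^{\ast}$ and $\ell\in S_{1}$ we have
\begin{equation}
\rho_{tQ,\,uF+\ell Q}=(tu)^{-1}\rho_{Q,F}. \label{res}
\end{equation}

Let $W$ be a finite-dimensional algebraic representation of $GL_{4}$. We say that $W$ has degree $n$ if a scalar $t$ acts on it by $t^{n}$. Let $W(\mathbb{E})$ be the bundle associated with $\mathbb{E}$ and $W$. Then $\rho$ identifies $\mu^{\ast}W(\mathbb{E})$ with the trivial bundle with fibre $W$.

\begin{proposition}
\label{dict}Let $W$ have degree $n$. Pullback by $\mu$ identifies the space $H^{0}(\mathcal{M}^{\circ},W(\mathbb{E}))$ with the space of $SL_{4}$-equivariant regular maps $c:A^{\mathrm{sm}}\rightarrow W$ such that
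\begin{equation}
c(tQ,uF+\ell Q)=(tu)^{n}c(Q,F). \label{cov}
\end{equation}
If the section extends to $\overline{\mathcal{M}}_{4}-(D_{1}\cup D_{2})$, then $c$ is a polynomial map on $A$.
\end{proposition}

\textbf{Proof:} We have $\mathcal{M}^{\circ}=[H/PGL_{4}]$, and $SL_{4}$ maps onto $PGL_{4}$. Also $A^{\mathrm{sm}}\rightarrow H$ is a torsor under $\Gamma\rtimes\mathbb{G}_{m}^{2}$. So the sections of $W(\mathbb{E})$ on $\mathcal{M}^{\circ}$ are the sections of $\mu^{\ast}W(\mathbb{E})$ on $A^{\mathrm{sm}}$ that are invariant under $SL_{4}$ and under $\Gamma\rtimes\mathbb{G}_{m}^{2}$. In the trivialization $\rho$ the first invariance is the equivariance of $c$. By (\ref{res}) the second one is (\ref{cov}).

If the section extends as stated, then $c$ is regular on $A^{\mathrm{nod}}$. By Lemma \ref{codim} it is then regular on $A$. Proposition \ref{dict} is proved. $\blacksquare$

\subsection{The Koecher Principle}

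The next statement is an analogue of the classical fact that Siegel modular forms of degree at least two are holomorphic at infinity.

\begin{proposition}
\label{koecher}Every section of $W(\mathbb{E})$ on $\mathcal{M}^{\circ}$ extends to $\overline{\mathcal{M}}_{4}-(D_{1}\cup D_{2})$.
\end{proposition}

\textbf{Proof:} The hyperelliptic locus has codimension two, so it is enough to exclude a pole along $D_{0}$. Suppose that a section has a pole of order $a>0$. Its leading term is a non-zero section of $W(\mathbb{E})(aD_{0})$ on $D_{0}-(D_{1}\cup D_{2})$. We will show that it vanishes at every irreducible curve with one node. These curves are dense in $D_{0}$, so this is a contradiction.

Such a curve is obtained from a smooth curve $X$ of genus three by gluing two points $p_{0}\neq q_{0}$. The difference map $X\times X\rightarrow\mathrm{Jac}(X)$ sends the diagonal to $0$, and it does not send $(p_{0},q_{0})$ to $0$. Choose an ample divisor on $\mathrm{Jac}(X)$ that contains $p_{0}-q_{0}$ and misses $0$. Its preimage contains an irreducible complete curve through $(p_{0},q_{0})$ that is disjoint from the diagonal. Let $B$ be the normalization of this curve, with its two maps $p,q:B\rightarrow X$.

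Gluing the graphs of $p$ and $q$ in $X\times B$ gives a family of irreducible curves with one node. On $B$ the bundle $\mathcal{O}(D_{0})$ becomes $p^{\ast}T_{X}\otimes q^{\ast}T_{X}$, see \cite[Section 3D]{HM}. Its degree is negative. The residue at $p$ gives an exact sequence
\[
0\rightarrow H^{0}(X,\omega_{X})\otimes\mathcal{O}_{B}\rightarrow\mathbb{E}|_{B}\rightarrow\mathcal{O}_{B}\rightarrow0.
\]
So the structure group of $\mathbb{E}|_{B}$ reduces to a unipotent group, and $W(\mathbb{E})|_{B}$ is an iterated extension of trivial line bundles. Hence $W(\mathbb{E})(aD_{0})|_{B}$ has no non-zero sections. Proposition \ref{koecher} is proved. $\blacksquare$

\begin{corollary}
\label{nopoles}$H^{0}(H,L^{n})=H^{0}(\overline{H},L^{n})$ for every integer $n$.
\end{corollary}

\textbf{Proof:} A section of $L^{n}$ on $H$ is a regular function on $A^{\mathrm{sm}}$ satisfying (\ref{cov}). It lies in a finite-dimensional $SL_{4}$-stable space $E$ of such functions. Evaluation gives an equivariant map $c:A^{\mathrm{sm}}\rightarrow E^{\ast}$ satisfying (\ref{cov}). A scalar $\zeta\in SL_{4}$ sends $(Q,F)$ to $(\zeta^{2}Q,\zeta^{3}F)$, so it acts on $E^{\ast}$ by $\zeta^{5n}=\zeta^{n}$. Therefore $E^{\ast}$ extends to a representation of $GL_{4}$ of degree $n$. By Propositions \ref{dict} and \ref{koecher} the map $c$ is polynomial. $\blacksquare$

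\subsection{Effective and Movable Divisors}

\begin{theorem}
\label{cones}The effective cone of $\overline{H}$ is spanned by $\mathcal{O}(1,0)$ and $\Delta$. The movable cone is spanned by $\mathcal{O}(1,0)$ and $L$.
\end{theorem}

\textbf{Proof:} For $a\geq0$, Corollary \ref{nopoles} gives
\begin{equation}
H^{0}(\overline{H},L^{n}(a\Delta))=\delta^{a}R_{n,n}. \label{fixed}
\end{equation}
In particular $h^{0}(\overline{H},\mathcal{O}(a\Delta))=1$. Thus $\Delta$ and $\mathcal{O}(1,0)$ are effective and not big, and by (\ref{class}) they are not proportional. Since the Picard number is two, they span the effective cone.

The bundle $\mathcal{O}(1,0)$ is globally generated. By fact \textbf{a} and Proposition \ref{dict}, some positive power of $L$ has sections with no common zero on $A^{\mathrm{nod}}$. By Lemma \ref{codim} this power has no fixed component. An effective class outside the cone spanned by $\mathcal{O}(1,0)$ and $L$ is proportional to $L^{n}(a\Delta)$ with $n\geq0$ and $a>0$. By (\ref{fixed}) all its multiples have $\Delta$ as a fixed component. Theorem \ref{cones} is proved. $\blacksquare$

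The nef cone is spanned by $\mathcal{O}(1,0)$ and $\mathcal{O}(2,1)$, and both are globally generated \cite{B1}.

\section{Symmetric Powers of the Hodge Bundle}

In this section we show that an arbitrarily small twist by $\lambda$ produces sections of the symmetric powers of $\mathbb{E}$, and that there are no sections without a twist.

\subsection{The Existence Theorem}

\begin{theorem}
\label{exist}For every integer $r\geq1$ there is an integer $j\geq1$ such that
\[
H^{0}(\overline{\mathcal{M}}_{4},\mathrm{Sym}^{rj}\mathbb{E}\otimes\lambda^{j})\neq0.
\]
\end{theorem}

\textbf{Proof:} Let $P$ be the bundle of one-dimensional quotients of $\mathbb{E}$, and let $h$ be the class of $\mathcal{O}_{P}(1)$. The stack $P$ has dimension $12$. Its coarse space is a normal projective variety, to which multiples of $h$ and $\lambda$ descend. Both classes are nef by facts \textbf{a} and \textbf{b}. So all their mixed intersection numbers are non-negative, and
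\[
(rh+\lambda)^{12}\geq\binom{12}{3}r^{3}\,h^{3}\lambda^{9}>0.
\]
A nef class with positive top self-intersection is big \cite[Theorem 2.2.16]{La}. Hence $j(rh+\lambda)$ has a non-zero section for some $j\geq1$. The direct image of this bundle is $\mathrm{Sym}^{rj}\mathbb{E}\otimes\lambda^{j}$. Theorem \ref{exist} is proved. $\blacksquare$

\subsection{Jacobians with a Fixed Elliptic Factor}

Let $\Sigma$ be the space of complex symmetric $4\times4$ matrices, and let $\mathfrak{h}_{4}\subset\Sigma$ be the Siegel upper half-space. To $\tau\in\mathfrak{h}_{4}$ corresponds the principally polarized abelian variety $\mathbb{C}^{4}/(\tau\mathbb{Z}^{4}+\mathbb{Z}^{4})$. We denote by $z$ the coordinate on its Lie algebra $\mathbb{C}^{4}$. Let $G(3)\subset Sp_{8}(\mathbb{Z})$ be the principal congruence subgroup of level three. The quotient $\mathcal{A}=G(3)\backslash\mathfrak{h}_{4}$ is smooth and quasi-projective of dimension $10$. It carries a Hodge bundle $\mathbb{E}$, whose fibres are the duals of the Lie algebras.

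Let $T\subset\mathcal{A}$ be the closure of the locus of Jacobians. It is a hypersurface. Let $T^{\circ}\subset T$ be the open set of Jacobians of smooth non-hyperelliptic curves. The complement $T-T^{\circ}$ consists of hyperelliptic Jacobians and of products, so it has dimension $7$. By the global and local Torelli theorems \cite{OS}, $T^{\circ}$ is smooth, and the moduli space of non-hyperelliptic curves with a level three structure is an \'{e}tale double cover of it. The covering involution changes the sign of the level structure and acts on $\mathbb{E}$ by $-1$.

Fix an even integer $k>0$ and a section
\[
s\in H^{0}(\mathcal{M}^{\circ},\mathrm{Sym}^{k}\mathbb{E}).
\]
Since $k$ is even, $s$ descends to $T^{\circ}$. Since $T-T^{\circ}$ has codimension two in $T$, the section $s$ then extends to the normalization $T^{\nu}$ of $T$. Let $J\subset\mathfrak{h}_{4}$ be the preimage of $T^{\circ}$. It is a smooth locally closed hypersurface. On $J$ the section $s$ is a holomorphic function
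\[
f(\tau,z),\qquad\tau\in J,\ z\in\mathbb{C}^{4},
\]
which is a homogeneous polynomial of degree $k$ in $z$.

For $a,b,a^{\prime},b^{\prime}\in\mathbb{R}^{4}$ with $(a,b)\neq0$, set
\begin{equation}
\Lambda=\{\tau\in\mathfrak{h}_{4}:\ \tau a^{\prime}+b^{\prime}=i(\tau a+b)\}. \label{leaf}
\end{equation}

\begin{proposition}
\label{constant}If $a,b,a^{\prime},b^{\prime}$ are rational, then the function $\tau\mapsto f(\tau,\tau a+b)$ is locally constant on $\Lambda\cap J$.
\end{proposition}

\textbf{Proof:} We may assume that $\Lambda$ is not empty. The isomorphism $\mathbb{R}^{8}\rightarrow\mathbb{C}^{4}$ given by $(x,y)\mapsto\tau x+y$ defines a complex structure $I_{\tau}$ on $\mathbb{R}^{8}$. This identifies $\mathfrak{h}_{4}$ with the set of positive complex structures compatible with the standard symplectic form. Put $v=(a,b)$ and $v^{\prime}=(a^{\prime},b^{\prime})$. Then (\ref{leaf}) says that $I_{\tau}v=v^{\prime}$. So $v$ and $v^{\prime}$ span a rational symplectic plane $\Pi$, and $\Lambda$ is the Siegel space of degree three attached to $\Pi^{\perp}$.

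The elements of $G(3)$ that fix $v$ and $v^{\prime}$ form a torsion-free arithmetic subgroup of $Sp(\Pi^{\perp})$. Let $\mathcal{S}$ be the quotient of $\Lambda$ by this subgroup. By \cite{BB}, $\mathcal{S}$ is a quasi-projective variety of dimension $6$, and it has a projective compactification $\mathcal{S}^{\ast}$ with $\dim(\mathcal{S}^{\ast}-\mathcal{S})\leq3$. By Borel's theorem \cite{Bo}, the map $\mathcal{S}\rightarrow\mathcal{A}$ is algebraic.

Since the homology class $v$ is fixed, $z=\tau a+b$ descends to a holomorphic section of $\mathbb{E}^{\ast}$ on $\mathcal{S}$. Evaluating $s$ on it, we get a holomorphic function $\varphi$ on
\[
\mathcal{S}\times_{\mathcal{A}}T^{\nu}.
\]
Near the point given by some $\tau\in\Lambda\cap J$, this fibre product is isomorphic to $\Lambda\cap J$, and $\varphi$ is the function in the statement.

Let $V$ be the normalization of an irreducible component through this point. Since $J$ is a hypersurface, $\dim V\geq5$. The map $V\rightarrow\mathcal{S}$ is finite. Let $V^{\ast}$ be the normalization, in the function field of $V$, of the closure of the image of $V$ in $\mathcal{S}^{\ast}$. Then $V^{\ast}$ is normal and projective, it contains $V$, and $\dim(V^{\ast}-V)\leq3$. So $V^{\ast}-V$ has codimension at least two. By the Riemann extension theorem $\varphi$ extends holomorphically to $V^{\ast}$, and hence it is constant on $V$. Proposition \ref{constant} is proved. $\blacksquare$

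\subsection{A Differential Equation}

Write $Y=\mathrm{Im}\,\tau$. For a tangent vector $\xi\in T_{\tau}J\subset\Sigma$ define
\begin{equation}
(\nabla_{\xi}f)(\tau,z)=(\partial_{\xi}f)(\tau,z)+\frac{1}{2i}\,\partial_{z}f(\tau,z)\cdot\xi Y^{-1}z. \label{nabla}
\end{equation}
Here $\partial_{\xi}$ is the holomorphic derivative along $J$, and $\partial_{z}f$ is the row vector of the partial derivatives in $z$. The expression (\ref{nabla}) is linear in $\xi$ and polynomial in $z$. It is the covariant derivative for the Hodge metric, although we use only the formula.

\begin{proposition}
\label{parallel}$\nabla_{\xi}f=0$ for all $\tau\in J$ and all $\xi\in T_{\tau}J$.
\end{proposition}

\textbf{Proof:} Fix $\tau_{0}\in J$, and let $Y=\mathrm{Im}\,\tau_{0}$. The tangent space $\Theta=T_{\tau_{0}}J$ is a hyperplane in $\Sigma$. So there is a non-zero $q\in\Sigma$ such that
\[
\Theta=\{\xi\in\Sigma:\ \mathrm{tr}(q\xi)=0\}.
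\]
We regard $q$ as the quadratic form $q(u)=u^{t}qu$. For $w\in\mathbb{C}^{4}-\{0\}$ put
\[
w^{\perp}=\{u:\ u^{t}w=0\},\qquad K_{w}=\{\xi\in\Sigma:\ \xi w=0\}.
\]
The space $K_{w}$ has dimension $6$ and is spanned by the matrices $uu^{t}$ with $u\in w^{\perp}$. Let $U$ be the set of those $w$ for which $K_{w}\not\subset\Theta$. Equivalently, $q$ is not identically zero on $w^{\perp}$. The set $U$ is Zariski open and not empty. The spaces $K_{w}\cap\Theta$ form an algebraic vector bundle of rank $5$ on $U$.

\begin{lemma}
\label{directions}Let $z\in\mathbb{C}^{4}$ be such that $w=Y^{-1}\overline{z}$ lies in $U$. Then $(\nabla_{\xi}f)(\tau_{0},z)=0$ for every $\xi\in K_{w}\cap\Theta$.
\end{lemma}

\textbf{Proof:} Define real vectors $a,b,a^{\prime},b^{\prime}$ by
\[
z=\tau_{0}a+b,\qquad iz=\tau_{0}a^{\prime}+b^{\prime}.
\]
Then $a=Y^{-1}\mathrm{Im}\,z$ and $a^{\prime}=Y^{-1}\mathrm{Re}\,z$, so $a^{\prime}-ia=w$. The set $\Lambda\cap J$ contains $\tau_{0}$ and is the zero set of the holomorphic map
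\[
\Psi:J\rightarrow\mathbb{C}^{4},\qquad\Psi(\tau)=\tau(a^{\prime}-ia)+(b^{\prime}-ib).
\]
The differential of $\Psi$ at $\tau_{0}$ is $\xi\mapsto\xi w$. Its kernel $K_{w}\cap\Theta$ has dimension $5$, while $\dim J=9$. So $\Psi$ is a submersion at $\tau_{0}$.

Approximate $(a,b,a^{\prime},b^{\prime})$ by rational quadruples $(a_{m},b_{m},a_{m}^{\prime},b_{m}^{\prime})$, and let $\Lambda_{m}$ be the corresponding sets (\ref{leaf}). We apply the implicit function theorem with parameters. For large $m$ it gives smooth points $\tau_{m}\in\Lambda_{m}\cap J$ and tangent vectors $\xi_{m}$ to $\Lambda_{m}\cap J$ at $\tau_{m}$, such that $\tau_{m}\rightarrow\tau_{0}$ and $\xi_{m}\rightarrow\xi$. By Proposition \ref{constant}, the derivative of $f(\tau,\tau a_{m}+b_{m})$ along $\xi_{m}$ is zero. In the limit we obtain
\[
(\partial_{\xi}f)(\tau_{0},z)+\partial_{z}f(\tau_{0},z)\cdot\xi a=0.
\]
Finally $\xi Y^{-1}\overline{z}=\xi w=0$, and therefore
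\[
\xi a=\frac{1}{2i}\,\xi Y^{-1}(z-\overline{z})=\frac{1}{2i}\,\xi Y^{-1}z.
\]
Lemma \ref{directions} is proved. $\blacksquare$

\textbf{Completion of the proof of Proposition \ref{parallel}:} Consider the pairs $(z,w)\in\mathbb{C}^{4}\times U$ for which the linear form $\xi\mapsto(\nabla_{\xi}f)(\tau_{0},z)$ vanishes on $K_{w}\cap\Theta$. They form a Zariski closed subset of $\mathbb{C}^{4}\times U$. By Lemma \ref{directions} this subset contains a non-empty open part of
\[
\{(z,Y^{-1}\overline{z}):\ z\in\mathbb{C}^{4}\}.
\]
This is a maximal totally real subspace of $\mathbb{C}^{4}\times\mathbb{C}^{4}$, so every non-empty open part of it is Zariski dense. Hence the vanishing holds for all $(z,w)\in\mathbb{C}^{4}\times U$.

Now fix $z$, and choose $q^{\prime}\in\Sigma$ such that $(\nabla_{\xi}f)(\tau_{0},z)=\mathrm{tr}(q^{\prime}\xi)$ on $\Theta$. For $w\in U$, the form $\mathrm{tr}(q^{\prime}\xi)$ on $K_{w}$ vanishes on the kernel of $\mathrm{tr}(q\xi)$. So $q^{\prime}$ is a constant multiple of $q$ on $w^{\perp}$. Any two vectors $u_{1},u_{2}$ with $q(u_{1})q(u_{2})\neq0$ lie in a common hyperplane $w^{\perp}$, and this $w$ belongs to $U$. It follows that
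\[
\frac{q^{\prime}(u_{1})}{q(u_{1})}=\frac{q^{\prime}(u_{2})}{q(u_{2})}.
\]
Thus $q^{\prime}$ is a multiple of $q$, and $\mathrm{tr}(q^{\prime}\xi)=0$ on $\Theta$. Proposition \ref{parallel} is proved. $\blacksquare$

\subsection{The Vanishing Theorem}

\begin{theorem}
\label{vanish}$H^{0}(\mathcal{M}^{\circ},\mathrm{Sym}^{k}\mathbb{E})=0$ for every $k>0$.
\end{theorem}

\textbf{Proof:} The square of a non-zero section is non-zero, so we may assume that $k$ is even. Let $s$ and $f$ be as above, and let $\tau_{0}\in J$. The determinant is an irreducible polynomial of degree four on $\Sigma$. Hence the hyperplane $T_{\tau_{0}}J$ contains an invertible matrix $\xi_{0}$. Extend $\xi_{0}$ to a holomorphic vector field $\xi$ on a neighborhood of $\tau_{0}$ in $J$. By Proposition \ref{parallel},
\begin{equation}
\partial_{\xi}f+\frac{1}{2i}\,\partial_{z}f\cdot\xi Y^{-1}z=0 \label{eq}
\end{equation}
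on this neighborhood, for all $z$.

Differentiate (\ref{eq}) at $\tau_{0}$ in the antiholomorphic direction $\overline{\xi}_{0}$. The only factor that is not holomorphic in $\tau$ is $Y^{-1}$. Since $Y=(\tau-\overline{\tau})/2i$, the derivative of $Y^{-1}$ is $Y^{-1}\overline{\xi}_{0}Y^{-1}/2i$. We obtain
\begin{equation}
\partial_{z}f(\tau_{0},z)\cdot Mz=0,\qquad M=\left(\xi_{0}Y^{-1}\overline{\xi}_{0}\right)Y^{-1}. \label{curv}
\end{equation}
The matrix $\xi_{0}$ is symmetric and invertible, so $\xi_{0}Y^{-1}\overline{\xi}_{0}$ is Hermitian and positive definite. So is $Y^{-1}$. Their product $M$ is therefore diagonalizable with positive eigenvalues $m_{1},\dots,m_{4}$.

In coordinates that diagonalize $M$, the operator $g\mapsto\partial_{z}g\cdot Mz$ multiplies the monomial with exponents $e_{1},\dots,e_{4}$ by $\sum e_{l}m_{l}$. This number is positive for every monomial of degree $k$. Hence (\ref{curv}) implies $f(\tau_{0},z)=0$ for all $z$. Since $\tau_{0}$ was arbitrary, $s=0$. Theorem \ref{vanish} is proved. $\blacksquare$

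\section{Failure of Finite Generation}

We can now return to the ring $R$ and prove the relations (\ref{intro}).

\begin{definition}
The space of covariants of degree $n$ and order $k$ is
\[
\mathcal{C}_{n,k}=(R_{n,n}\otimes S_{k})^{SL_{4}}.
\]
\end{definition}

The elements of $\mathcal{C}_{n,k}$ are the $SL_{4}$-equivariant polynomial maps $A\rightarrow S_{k}$ that satisfy (\ref{cov}). The sum $\mathcal{C}=\bigoplus\mathcal{C}_{n,k}$ is a subring of a polynomial ring, so it is a bigraded integral domain.

\begin{proposition}
\label{ratio}\textbf{i.} If $\mathcal{C}_{n,k}\neq0$ and $(n,k)\neq(0,0)$, then $k<n$.

\textbf{ii.} For every $r\geq1$ there is $j\geq1$ such that $\mathcal{C}_{(r+4)j,\,rj}\neq0$.
\end{proposition}

\textbf{Proof:} The representation $W=S_{k}\otimes(\det S_{1})^{j}$ has degree $k+4j$. It restricts to $S_{k}$ on $SL_{4}$, and $W(\mathbb{E})=\mathrm{Sym}^{k}\mathbb{E}\otimes\lambda^{j}$. So \textbf{ii} follows from Theorem \ref{exist} and Proposition \ref{dict}. In the same way, fact \textbf{a} gives a non-zero element $e\in\mathcal{C}_{m,0}$ for some $m>0$.

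Taking $j=0$ in Proposition \ref{dict}, we see that $\mathcal{C}_{k,k}$ embeds in the space $H^{0}(\mathcal{M}^{\circ},\mathrm{Sym}^{k}\mathbb{E})$. By Theorem \ref{vanish}, $\mathcal{C}_{k,k}=0$ for $k>0$. Suppose now that $c\in\mathcal{C}_{n,k}$ is non-zero, with $k\geq n$ and $k>0$. Then $c^{m}e^{k-n}$ is a non-zero element of $\mathcal{C}_{mk,mk}$, which is impossible. This gives \textbf{i}. Proposition \ref{ratio} is proved. $\blacksquare$

\begin{theorem}
\label{main}For every $m\geq1$ the ring
\[
R(L^{m})=\bigoplus_{n\geq0}H^{0}(\overline{H},L^{mn})
\]
is not finitely generated. The ring $R=\mathbb{C}[S_{2}\oplus S_{3}]^{\Gamma}$ is not finitely generated, and $\overline{H}$ is not a Mori dream space.
\end{theorem}

\textbf{Proof:} Suppose that $R(L^{m})$ is finitely generated. The group $SL_{4}$ is reductive, so by Hilbert's theorem the ring
\[
\Big(R(L^{m})\otimes\bigoplus_{k\geq0}S_{k}\Big)^{SL_{4}}=\bigoplus_{m|n}\ \bigoplus_{k\geq0}\mathcal{C}_{n,k}
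\]
is finitely generated as well. Choose finitely many non-constant bihomogeneous generators. By part \textbf{i} of Proposition \ref{ratio}, there is a number $\theta<1$ such that each of them satisfies $k\leq\theta n$. The same inequality then holds for every non-zero bihomogeneous element of this ring.

On the other hand, the $m$-th powers of the covariants in part \textbf{ii} belong to this ring and have $k/n=r/(r+4)$. For large $r$ this exceeds $\theta$, which is a contradiction.

Finally, $R(L)$ is the ring of invariants in $R$ of the torus acting by $(Q,F)\mapsto(tQ,t^{-1}F)$. If $R$ were finitely generated, $R(L)$ would be too. Theorem \ref{main} is proved. $\blacksquare$

\begin{remark}
By Theorem \ref{cones}, $L$ is big and movable. Its base locus is not empty, since it lies outside the nef cone. Theorem \ref{main} says that no projective birational model of $\overline{H}$ that is isomorphic to it in codimension one makes $L$ semiample.
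\end{remark}

\section{Generalizations}

We conclude by extending Theorem \ref{main} in two directions. First we enlarge the ambient projective space, and then we change the compactification of $H$.

\subsection{Complete Intersections in Higher Dimension}

Let $R^{(N)}$ be the ring of polynomials in a quadratic form $Q$ and a cubic form $F$ in $x_{0},\dots,x_{N}$ that are invariant under all substitutions $F\mapsto F+\ell Q$. As in Section 2, it is the Cox ring of $\overline{H}{}_{2,3}^{(N)}$.

\begin{theorem}
\label{allN}For every $N\geq3$ the ring $R^{(N)}$ is not finitely generated, and $\overline{H}{}_{2,3}^{(N)}$ is not a Mori dream space.
\end{theorem}

\textbf{Proof:} Forms in $x_{0},\dots,x_{3}$ can be regarded as forms in $x_{0},\dots,x_{N}$. Forms in $x_{0},\dots,x_{N}$ can be restricted to $x_{4}=\dots=x_{N}=0$. Both operations are ring homomorphisms, so they respect the substitutions $F\mapsto F+\ell Q$. They induce homomorphisms
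\[
R\longrightarrow R^{(N)}\longrightarrow R
\]
whose composition is the identity. Hence $R$ is a quotient of $R^{(N)}$, and we apply Theorem \ref{main}. Theorem \ref{allN} is proved. $\blacksquare$

\subsection{Other Compactifications of the Hilbert Scheme}

The variety $H$ can also be compactified by subschemes, by cycles or by stable maps. The next theorem applies to the normalizations of the projective varieties so obtained.

\begin{theorem}
\label{compact}Let $Z$ be a normal projective variety that contains $H$ as a dense open subset. Then $Z$ is not a Mori dream space, and $Z-H$ contains a divisor.
\end{theorem}

\textbf{Proof:} Suppose that $Z$ is a Mori dream space. In particular it is $\mathbb{Q}$-factorial. So for some $m\geq1$ the bundle $L^{m}|_{H}$ extends to a line bundle $L_{Z}$ on $Z$. Also there are effective Cartier divisors $E_{1},\dots,E_{r}$ whose supports are the components of codimension one of $Z-H$. On a Mori dream space the section ring of any finite collection of line bundles is finitely generated \cite{HK}. Hence so is
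\[
\bigoplus_{n,a_{1},\dots,a_{r}\geq0}H^{0}\big(Z,L_{Z}^{n}(a_{1}E_{1}+\dots+a_{r}E_{r})\big).
\]
Since $Z$ is normal, restriction to $H$ maps this ring onto $\bigoplus_{n\geq0}H^{0}(H,L^{mn})$. By Corollary \ref{nopoles} the latter ring is $R(L^{m})$. This contradicts Theorem \ref{main}.

Suppose next that $Z-H$ has codimension at least two. The classes $(1,1)$ and $(33,34)$ form a basis of $\mathbb{Z}^{2}$. So by (\ref{class}) the Picard group of $H$ is generated by $L$. An ample line bundle on $Z$ therefore restricts to $L^{m}$ for some integer $m$. By the normality of $Z$ and Corollary \ref{nopoles}, its section ring is $\bigoplus_{n\geq0}H^{0}(\overline{H},L^{mn})$. The dimensions of the graded pieces are unbounded, so $m>0$. The section ring of an ample bundle is finitely generated, and we again contradict Theorem \ref{main}. Theorem \ref{compact} is proved. $\blacksquare$

\begin{remark}
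The quotient $H/PGL_{4}$ does have a projective compactification with boundary of codimension two, namely the normalization of its closure in the Satake compactification. By Theorem \ref{compact} this property is lost when the curves are placed in a fixed $\mathbb{P}^{3}$.
\end{remark}

\end{document}
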